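\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bessel modules and generic summands]
{A local-global principle for Bessel modules and the generic summand conjecture}
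\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of a special orthogonal or unitary group, with a generic global Arthur parameter. For isotropic unitary groups in at least $500$ variables, we prove that $\pi$ has a non-zero Bessel coefficient of positive depth if and only if none of its archimedean components is a highest or lowest weight module. This follows from an asymptotic formula for the norm of each Fourier-Jacobi coefficient, including the one of index zero. We prove the generic summand conjecture of Jiang and Zhang when the first occurrence index is at most one, with the same bound on the dimension in the unitary case of index one. We also show that $\pi$ is always a twisted automorphic descent, which was known in general only under that conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A branching law describes how a representation of a group $G$ breaks up over a subgroup $H$. Before describing the pieces, one has to know that there are any. For automorphic forms this is a real question. The restriction is usually combined with an integration over a unipotent group, and such an integral can vanish for no local reason: the constant terms of a cusp form are zero, although almost all of its local Jacquet modules are not.

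Jiang, Liu and Xu \cite{JLX} studied the reciprocal form of this question, in which a representation of $H=\mathrm{SO}_3$ is given and one of $G$ is to be found. They used the twisted automorphic descent of \cite{JZ20}. The objective of this paper is the direct form, in which the representation of $G$ is given. It is the hypothesis on which the construction of cuspidal modules in \cite{JZ20} rests.

\subsection{The branching problem and the generic summand conjecture}
Let $F$ be a number field with adele ring $\BA$, and let $E$ be $F$ or a quadratic extension of $F$. Let $V$ be a non-degenerate quadratic or Hermitian space over $E$ of dimension $N$, and let $G=G(V)$ be its special orthogonal or unitary group. To avoid low rank conventions we assume $N\geq 6$. Each representation in the discrete spectrum of $G$ has a global Arthur parameter
\begin{equation}\label{param}
\phi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_s,b_s),
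\end{equation}
where the $\tau_i$ are unitary cuspidal representations of general linear groups over $E$. The parameter is {\sl simple} if $s=1$. It is {\sl generic} if all $b_i=1$, and then we write $\phi=\phi_\tau$ with $\tau=\tau_1\boxplus\cdots\boxplus\tau_s$.

Throughout, $\pi$ is an irreducible space of cusp forms on $G(\BA)$ with a generic parameter $\phi_\tau$. Its Bessel coefficients of depth $\ell$ are automorphic functions on groups $H=G(W)$ with $\dim W=N-2\ell-1$ (see \S\ref{notation}). The {\sl first occurrence index} $\ell_0(\pi)$ is the largest depth at which one of them is non-zero.

\begin{conj}[Generic summand conjecture, {\cite[Conjecture 2.3]{JZ20}}]\label{gsc}
The representation $\pi$ has a non-zero Bessel period of depth $\ell_0(\pi)$ with some cuspidal representation $\sigma$ whose parameter is generic.
\end{conj}

Assuming this, Jiang and Zhang construct $\pi$ from $\tau$ and $\sigma$ by twisted descent, in answer to a question of Arthur and Schmid. The conjecture is known when $\pi$ is globally generic or has a subregular top Fourier coefficient \cite{JZ20}. For orthogonal groups and simple $\phi_\tau$ it follows from \cite[\S 3]{JZ21}. Recently Wen \cite{W} proved it for totally definite orthogonal groups whose spaces have maximal Witt index at every finite place. In that case $\ell_0(\pi)=0$.

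\subsection{The local-global principle and the twisted automorphic descent}
For unitary $G$, we call $\pi_v$ {\sl holomorphic} if $E_v/F_v=\BC/\BR$ and $\pi_v$ is a highest or lowest weight module. Our main results are the following.

\begin{thm}\label{main}
Let $\pi$ be as above.
\begin{itemize}
\item[(a)] Let $G$ be unitary, with $V$ isotropic and $N\geq 500$. Then $\ell_0(\pi)\geq 1$ if and only if no $\pi_v$ is holomorphic. In this case $\pi$ has a non-zero Bessel period of depth one with a cuspidal $\sigma$ whose parameter $\phi_\sigma$ is simple and generic, and $L(\frac12,\phi_\tau\times\phi_\sigma)\neq0$.
\item[(b)] Conjecture \ref{gsc} holds if $\ell_0(\pi)=0$. It holds if $\ell_0(\pi)=1$ and either $G$ is orthogonal or $N\geq 500$. In particular, it holds for all orthogonal groups of $F$-rank at most one, and for all such unitary groups with $N\geq500$.
\item[(c)] Let $G$ be arbitrary and let $W\subset V$ be any non-degenerate hyperplane. Then $\pi$ has a non-zero period with a cuspidal representation $\sigma$ of $G(W)(\BA)$ whose parameter is generic. Hence $\pi$ is the automorphic descent of $\tau$ twisted by $\sigma$, in the sense of Theorem \ref{descent}.
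\end{itemize}
\end{thm}

We do not prove Conjecture \ref{gsc} for $\ell_0(\pi)\geq2$, and we have not tried to optimize the number $500$. Part (c) removes the conjecture from the construction of \cite{JZ20}, but its $\sigma$ occurs at depth zero, which need not be the first occurrence.

Part (a) is the hardest. It determines the {\sl hypercuspidal} representations with generic parameter, that is, those whose constant term along a long root subgroup $Z$ vanishes. For $N=3$ this notion goes back to Gelbart and Piatetski-Shapiro \cite{GPS}. The trivial character of $Z$ has measure zero in every local spectrum, so density arguments do not see it. Nor can one raise a nilpotent orbit as in \cite{JLX}: if $V$ has Witt index one, the reductive stabilizer of the minimal orbit is anisotropic.

Instead we compute the norm of the constant term along $Z$ by the circle method (Theorem \ref{asymptotic}). The same formula holds for every non-zero index, where it is an analogue of the bound conjectured by Kohnen for Siegel cusp forms (see \cite{K}). On the minor arcs we amplify at an auxiliary place $u$. This reduces the problem to the decay of matrix coefficients of a {\sl product} of two translates of our form. Such a product lies mostly in large $K$-types at $u$. Large $K$-types at one place exclude a long block in \eqref{param}, and so force decay at all the other places.

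The use of the Cauchy-Schwarz inequality together with a spectral gap is modelled on Venkatesh \cite{V}, and the averaging over $K$-types on Bernstein and Reznikov \cite{BR}. The link between the size of a representation and its decay goes back to Howe \cite{H}. Part (c) and the orthogonal case of Part (b) are much softer. They adapt the argument of Burger and Sarnak \cite{BS}, which was applied to periods in \cite{HL} and \cite{JZ20b}. A quantitative version for definite groups is in \cite{W}.

The paper is organized as follows. In \S\ref{sec2} we recall the global results that we use, and in \S\ref{sec3} we prove the local ones. The asymptotic formula is proved in \S\ref{sec4}. We obtain Part (a) of Theorem \ref{main} in \S\ref{sec5}, and Parts (b) and (c) in \S\ref{sec6}.

\section{Bessel modules and global Arthur parameters}\label{sec2}

\subsection{Notation}\label{notation}
We write $[G]=G(F)\bs G(\BA)$, and give all such quotients of finite volume the volume one. Groups act on functions by right translation. Fix a non-trivial character $\psi$ of $F\bs\BA$. Fix good maximal compact subgroups $K_v\subset G(F_v)$, almost all of which stabilize self-dual lattices.

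Let $e_{\pm1},\dots,e_{\pm\ell}$ be isotropic vectors spanning $\ell$ orthogonal hyperbolic planes, with $\pair{e_i,e_{-i}}=1$. Let $V^{(\ell)}$ be their orthogonal complement, and $U_\ell$ the unipotent radical of the stabilizer of the flag defined by $e_1,\dots,e_\ell$. For $w\in V^{(\ell)}$ put
$$
\psi_{\ell,w}(n)=\psi\circ\mathrm{tr}_{E/F}\Big(\sum_{i=2}^\ell\pair{ne_i,e_{-(i-1)}}+\pair{nw,e_{-\ell}}\Big),\qquad
\varphi^{\ell,w}(g)=\int_{[U_\ell]}\varphi(ng)\ol{\psi_{\ell,w}(n)}\,dn .
$$
For $\ell=0$ we put $\varphi^{0,w}=\varphi$. If $w$ is anisotropic, then $\varphi^{\ell,w}$ is a {\sl Bessel coefficient of depth $\ell$}, and it is automorphic on $H_w=G(w^\perp\cap V^{(\ell)})$. Its inner products with cusp forms on $H_w(\BA)$ are the {\sl Bessel periods}. At a finite place, $J_{\ell,w}$ denotes the corresponding twisted Jacquet functor.

If $V$ is isotropic, put $e=e_1$ and $U=U_1$. Let $P=MU$ be the stabilizer of the line $Ee$, and let
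$$R=G(V^{(1)})\ltimes U$$
be the stabilizer of $e$. Let $a(t)\in M$ act on $e$ by $t^{-1}$ and trivially on $V^{(1)}$. If $G$ is orthogonal, then $U$ is abelian. If $G$ is unitary, then $U$ is a Heisenberg group with center $Z=\{z(x)\}\simeq\mathbb G_a$. The group $Z$ is central in $R$, and $a(t)^{-1}z(x)a(t)=z(t\bar tx)$. In both cases the characters of $U$ are the $\psi_{1,w}$.

\subsection{The global Arthur parameters}
We use the following consequences of the endoscopic classification \cite{A,M,KMSW,CZ,I}, whose last missing inputs are supplied by \cite{AGI,HD}. Let $\Pi$ be in the discrete spectrum of a group $G(V')$, with parameter \eqref{param}.
\begin{itemize}
\item[(A1)] Let $p$ be a prime which is large in terms of $E$ and $\dim V'$. If the group and $\Pi$ are unramified above $p$, then the Satake parameters of $\Pi$ above $p$ are those of $\phi$ (see \cite{S}).
\item[(A2)] If $\phi$ is generic, then each $\Pi_v$ lies in the $L$-packet of $\phi_v$.
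\item[(A3)] If the group is unitary and $v$ is a finite place split in $E$, then $\Pi_v$ is parabolically induced from the local components of the Speh representations $(\tau_i,b_i)$.
\end{itemize}
For a group that is not quasi-split, (A3) is obtained as in \cite{CZ}. By \cite{L}, the theta lift of $\Pi$ in the stable range lies in the discrete spectrum of a quasi-split unitary group. At $v$ it is, up to a twist, induced from $\Pi_v^\vee$ and a character. One applies \cite{M} and cancels this character, using the unique factorization of unitary representations of general linear groups.

By the theory of Eisenstein series, the representations in the continuous spectrum also have parameters of the form \eqref{param} satisfying (A1) and (A3). Recall that the Langlands exponents of each $\tau_{i,v}$ are less than $\frac12$ in absolute value.

\subsection{The twisted automorphic descent}
The next theorem is needed only for the assertions on $L$-values and descents in Theorem \ref{main}. It uses the local Gan-Gross-Prasad conjecture for generic parameters, which is now known (see \cite{MW,GI,C}).

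\begin{thm}[{\cite[Theorems 5.3, 5.7 and \S6]{JZ20}}]\label{descent}
Suppose that $\pi$ has a non-zero Bessel period, of any depth, with a cuspidal $\sigma$ whose parameter $\phi_\sigma$ is generic. Then $L(\frac12,\phi_\tau\times\phi_\sigma)\neq0$, and the Eisenstein series induced from $\tau|\det|^s\otimes\sigma$ has a non-zero residual representation $\CE_{\tau\otimes\sigma}$ at $s=\frac12$. Its Bessel coefficients with stabilizer $G$ span a cuspidal module $\CD(\tau;\sigma)$ isomorphic to $\pi$. If $G$ is even orthogonal, this module may instead be the sum of $\pi$ and its outer conjugate.
\end{thm}

Here we suppress the passages to contragredients and outer conjugates that the conventions of \cite{JZ20} require.

\section{Local aspects of the Bessel modules}\label{sec3}

\subsection{The matrix coefficients}
In this subsection $G$ is unitary, $V$ is isotropic and $N\geq12$. Let $Z_k\subset G(F_v)$ be the center of the unipotent radical of the stabilizer of an isotropic subspace of rank $k$. It consists of Hermitian $k\times k$ matrices, and it is $\Mat_k(F_v)$ if $v$ splits. For $n\in Z_k$, let $x_1\geq\dots\geq x_k$ be the numbers $\max(1,|d|_v)$, where $d$ runs over the elementary divisors or singular values of $n$.

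Up to logarithms, the Harish-Chandra function at $n$ is $\prod x_i^{-(N-2i+1)}$. Inducing from a tempered representation twisted by exponents of absolute value at most $B/2$ multiplies the bound of \cite{CHH} by at most $\prod x_i^B$. By (A2) we may take $B<1$ for $\pi_v$. Hence, for $K_v$-finite vectors,
\begin{equation}\label{decay}
|\pair{n\xi,\xi'}|\ll\prod_{i=1}^k x_i^{-(N-2i)}\qquad(\xi,\xi'\in\pi_v,\ n\in Z_k).
\end{equation}
If the residue cardinality $q_v$ is large in terms of $N$, the constants in Macdonald's formula are absorbed by one power of $x_1$. Put $\|x\|_v=\max(1,|x|_v)$. Then a spherical function $\omega$ whose exponents are at most $B/2$ in absolute value satisfies
\begin{equation}\label{spherical}
|\omega(z(x))|\leq\|x\|_v^{-(N-2-B)},
\quad\text{and also}\quad
[K_v:K_v\cap z(x)K_vz(x)^{-1}]\leq\|x\|_v^{2N}.
\end{equation}
By \eqref{decay}, we have a positive semi-definite form
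$$Q_v(\xi)=\int_{F_v}\pair{z(x)\xi,\xi}\,dx .$$

\begin{prop}\label{local}
If $\pi_v$ is not holomorphic, then $Q_v(\xi)>0$ for some $K_v$-finite $\xi$. If $\pi_v$ is holomorphic, then no non-zero continuous functional on its smooth vectors transforms under $U(F_v)$ by a non-trivial unitary character.
\end{prop}

\begin{proof}
Suppose first that $E_v/F_v$ is not $\BC/\BR$. Then $Z(F_v)$ lies in a group $Z_3$. The characters of $Z_3$ are the Hermitian forms $T$ on an isotropic subspace of rank three containing $e$, and restriction to $Z$ is the map $T\mapsto T(e,e)$. By \eqref{decay}, the $Z_3$-spectral measure of a vector $\xi\neq0$ has a continuous density, which is positive at some $T$. Every such $T$ is isotropic. So after translating $\xi$ by an element of the Levi subgroup, we may assume that $T(e,e)=0$. If $v$ is archimedean, a rotation suffices for this. The $Z$-spectral density of $\xi$ is then bounded below near $0$, and therefore $Q_v(\xi)>0$.

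Now let $E_v/F_v=\BC/\BR$, and suppose that $Q_v=0$. By \eqref{decay}, the $Z$-spectral measure of a pair of $K_v$-finite vectors has a $C^2$ density $d_{\xi,\xi'}$. It tends to zero at infinity, and so does its derivative. Since $d_{\xi,\xi}\geq0$ and $d_{\xi,\xi}(0)=0$, polarization gives $d_{\xi,\xi'}(0)=d'_{\xi,\xi'}(0)=0$. For $Y$ in the Lie algebra $\mathfrak g$, write $\Ad(z(-x))Y=Y+xY_1+x^2Y_2$. The Fourier transform of the identity $\pair{Yz(x)\xi,\xi'}=-\pair{z(x)\xi,Y\xi'}$ is
$$d_{Y\xi,\xi'}+d_{\xi,Y\xi'}=c_1d'_{Y_1\xi,\xi'}+c_2d''_{Y_2\xi,\xi'}$$
with constants $c_1,c_2$. The right side has integral zero over $(0,\infty)$. Thus the Hermitian form $\int_0^\infty d_{\xi,\xi'}$ is $\mathfrak g$-invariant, and it is a multiple of the inner product. It follows that the spectral projection to $(0,\infty)$ is $0$ or $1$, so the self-adjoint generator of $Z$ is semi-definite. The same holds for its average over $K_v$. This average comes from an element of the center of $\mathfrak k$ which is not central in $\mathfrak g$. Hence $\pi_v$ is holomorphic.

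For the second assertion, let $V_v=V^+\oplus V^-$ be the decomposition into definite subspaces defining $K_v$. We may take it compatible with $V^{(1)}_v$. Exchanging the signs if necessary, $\pi_v$ has a $K_v$-type $\kappa$ which is stable under the stabilizer $\mathfrak q$ of $V^+$ in $\mathfrak g_\BC=\mathrm{End}(V_v)$. For $y\in V_v^{(1)}$ put
$$Y=\pair{\cdot,e}y\quad\text{if }y\in V^+,\qquad Y=\pair{\cdot,y}e\quad\text{if }y\in V^- .$$
These are nilpotent elements of $\mathfrak q\cap\mathfrak u_\BC$, so they act nilpotently on $\kappa$. The differential of a non-trivial unitary character of $U(F_v)$ is non-zero on one of them. Hence every functional as in the statement vanishes on $\kappa$. The same is true of its translates by $P(F_v)$. Since $G(F_v)=P(F_v)K_v$, the functional is zero.
\end{proof}

\subsection{The twisted Jacquet modules}
Let $v$ be finite. We call a vector in a smooth representation {\sl cuspidal} if it lies in the sum of the supercuspidal Bernstein components. The group $M(F_v)$ acts on the vectors $w$ through its action on the characters $\psi_{1,w}$. An element $m$ gives an isomorphism $J_{1,w}\to J_{1,mw}$, compatible with $H_w\simeq H_{mw}$.

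\begin{lem}\label{localize}
Let $\rho$ be a smooth representation of $P(F_v)$, let $w_0$ be anisotropic, and let $\zeta\in J_{1,w_0}(\rho)$. Then $\zeta$ has a lift $\xi\in\rho$ whose image in each $J_{1,w}(\rho)$ is either zero or of the form $m\zeta$, with $m\in M(F_v)$ and $mw_0=w$.
\end{lem}

\begin{proof}
Take any lift $\xi_0$, and a compact open subgroup $B\subset M(F_v)$ fixing it. The orbit $Bw_0$ is compact and open in $V^{(1)}_v$. Choose $f\in C_c^\infty(U(F_v))$ such that $w\mapsto\int f\psi_{1,w}$ is its characteristic function, and put $\xi=\rho(f)\xi_0$.
\end{proof}

\begin{lem}\label{split}
Let $G$ be unitary and isotropic with $N\geq12$, and let $v$ split in $E$. There is a vector $\xi\in\pi_v$ with $Q_v(\xi)>0$ whose image in $J_{1,w}(\pi_v)$ is cuspidal if $\pair{w,w}\neq0$, and zero otherwise.
\end{lem}

\begin{proof}
Here $R(F_v)$ lies in a mirabolic subgroup of $\GL_N(F_v)$, and $\pi_v$ is generic and unitary. Let $\rho$ be a unitary supercuspidal representation of $\GL_N(F_v)$. The Kirillov models give a mirabolic embedding $\rho\to\pi_v$, which is isometric up to a constant by \cite{B}. So it suffices to find $\xi$ in $\rho$.

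For anisotropic $w_0$, the Rankin-Selberg integrals of \cite{JPSS} show that $J_{1,w_0}(\rho)$ has a supercuspidal quotient. Hence it contains a cuspidal vector $\zeta\neq0$. Let $\xi$ be the lift given by Lemma \ref{localize}.

If $Q_v(\xi)=0$, then $\int\pair{\xi,z(x)\xi'}\,dx=0$ for all $\xi'\in\rho$. Fix a unit vector $\xi'$. By Schur orthogonality, $\xi$ is a constant times $\int\pair{\xi,g\xi'}g\xi'\,dg$. Here we integrate modulo the center, and the integrand has compact support. Integrating first over $Z(F_v)$, we see that every $Z(F_v)$-invariant functional kills $\xi$. This contradicts $\zeta\neq0$.
\end{proof}

For a split group $H_w$, we call a vector $\zeta$ in a smooth $H_w(F_v)$-module {\sl good} if it has the following property. Every irreducible quotient in which $\zeta$ survives is unramified, and no two eigenvalues of its Satake parameter, in the standard representation, have ratio $q_v$.

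\begin{lem}\label{unramified}
Let $\ell\in\{0,1\}$. Suppose that $v\nmid2$, that $G$ and $H_w$ split over $F_v$, that $\pair{w,w}$ is a unit, and that $\psi_v$ is unramified. Suppose that $\pi_v$ is unramified with respect to a self-dual lattice. Then $J_{\ell,w}(\pi_v)$ contains a non-zero good vector and a non-zero cuspidal vector.
\end{lem}

\begin{proof}
We first show that $J_{\ell,w}(\pi_v)$ has a tempered unramified quotient and a supercuspidal quotient. If $G$ is unitary, every irreducible generic representation is a quotient \cite{JPSS}.

If $G$ is orthogonal, we use the local Gross-Prasad conjecture for generic parameters \cite{MW}, with the characters of \cite[\S 6]{GGP}. The parameter of $\pi_v$ is $\chi\oplus\chi^\vee$, where $\chi$ is a sum of unramified characters. By the Casselman-Shalika formula, $\pi_v$ corresponds to the trivial character of its component group. Let $\phi'$ be a tempered parameter of $H_w$. The Gross-Prasad character is trivial on the component group of $\phi'$. The component group of $\chi\oplus\chi^\vee$ is trivial, unless $N$ is even and both $1$ and the unramified quadratic character $\eta$ occur. In that case the value on its generator is
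$$\epsilon(\phi')\epsilon(\phi'\otimes\eta)=(-1)^{a(\phi')},$$
where $a(\phi')$ is the conductor. So a generic member of the packet of $\phi'$ is a quotient whenever $N$ is odd or $a(\phi')$ is even.

This applies to a regular unramified $\phi'$. It also applies to a suitable sum of distinct irreducible two-dimensional representations of the Weil group, whose packet is supercuspidal. For odd $N$, take orthogonal ones whose determinants have product $1$. For even $N$, take symplectic ones induced from the unramified quadratic extension.

The supercuspidal quotient gives a non-zero cuspidal vector. Next, lift the spherical vector of the tempered unramified quotient to a spherical vector. Apply to it the Hecke operator with Satake transform $\prod_{i\neq j}(t_i-q_vt_j)$, where the $t_i$ are the standard eigenvalues. The result is good. It is non-zero because this transform does not vanish at tempered parameters.
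\end{proof}

\section{The norms of the Fourier-Jacobi coefficients}\label{sec4}

In this section $G$ is unitary, $V$ is isotropic and $N\geq500$. Fix a $K$-finite form $\varphi\in\pi$. For $\beta\in F$ put
$$\varphi_\beta(g)=\int_{F\bs\BA}\varphi(z(x)g)\psi(-\beta x)\,dx .$$
For $t\in\BA_E^\times$ put $\lambda=t\bar t$ and $X=|\lambda|^{1/2}$. Implied constants may depend on $G$ and $\varphi$.

\begin{thm}\label{asymptotic}
As $X\to\infty$, we have, uniformly in $\beta\in F$,
$$
X^2\int_{[R]}|\varphi_\beta(ra(t))|^2\,dr=\int_\BA\pair{z(x)\varphi,\varphi}\,\psi(-\beta x/\lambda)\,dx+O(X^{-1}).
$$
\end{thm}

Fix a finite place $u$ split in $E$, with ring of integers $\CO$, uniformizer $\varpi$ and residue cardinality $q$. Let $S$ consist of the archimedean places and all places above a finite set of primes. We take it so large that $u\in S$, that $\varphi$ is fixed by $K^S=\prod_{v\notin S}K_v$, and that (A1) and \eqref{spherical} apply outside $S$. For $x\in\BA$ put $\|x\|=\prod_v\|x\|_v$, and let $\|x^S\|$ be the same product over $v\notin S$. Define
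$$
C(x)=\int_{[R]}\varphi(ra(t)z(x))\,\ol{\varphi(ra(t))}\,dr,\qquad c(x)=\pair{z(x)\varphi,\varphi}.
$$
By \eqref{decay} and \eqref{spherical},
\begin{equation}\label{cbound}
c(x)\ll\|x\|^{3-N}.
\end{equation}
Since $Z$ is central in $R$, the function $C$ is periodic under $\lambda F$, and
\begin{equation}\label{circle}
X^2\int_{[R]}|\varphi_\beta(ra(t))|^2\,dr=\int_{\BA/\lambda F}C(x)\psi(-\beta x/\lambda)\,dx .
\end{equation}
So we have to compare $C$ with $c$.

\subsection{Equidistribution of the orbits of $R$}
For a bounded continuous function $\Psi$ on $[G]$, put
$$\mu_t(\Psi)=\int_{[R]}\Psi(ra(t))\,dr-\int_{[G]}\Psi(g)\,dg .$$
The functional $\mu_t$ is $R(\BA)$-invariant, and $C(x)-c(x)=\mu_t(z(x)\varphi\cdot\ol\varphi)$.

\begin{lem}\label{equi}
Let $\nu$ be a complex measure on a compact set $\CC\subset G(\BA)$. Suppose that its image on $R(\BA)\bs G(\BA)$ has a square-integrable density $f$, which is fixed by an open subgroup of $G(\BA_{\rm fin})$. Then for $X\geq1$,
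$$\int\mu_t(g\Psi)\,d\nu(g)\ll_\CC X^{2-N}\|f\|_2\|\Psi\|_2 .$$
\end{lem}

\begin{proof}
Put $\theta(f)(g)=\sum_{\gamma\in R(F)\bs G(F)}f(\gamma g)$. We claim that
\begin{equation}\label{apriori}
\|\theta(f)\|_2\ll_\CC\|f\|_2 .
\end{equation}
Let $f_0$ be the characteristic function of $R(\BA)\CC$. Then $|\theta(f)|^2\leq\theta(|f|^2)\theta(f_0)$. After unfolding, it suffices to bound $\int_{[R]}\theta(f_0)(rg)\,dr$ for $g\in\CC$. The integrand is at most the number of $y\in V$ with $r^{-1}y$ in a fixed compact set. Write $r=nm$ with $n\in U(\BA)$ and $m\in G(V^{(1)})(\BA)$, and count the components of $y$ in $Ee_{-1}$, $V^{(1)}$ and $Ee$, in this order. Up to a constant, the count is at most the number of $y_1\in V^{(1)}$ with $m^{-1}y_1$ in a fixed compact set. This is integrable in $m$ by Weil's convergence criterion \cite{We}, which proves \eqref{apriori}.

We may multiply $t$ by an element of $E^\times$ and absorb a bounded idele into $\nu$. So we may assume that $t=\varpi^{-n}$ with $n\geq0$. Then $X=q^n$. Let $L$ be $q^{N-1}$ times the push-forward of densities under left multiplication by $a(\varpi^{-1})$. It is a unitary operator on $L^2(R(\BA)\bs G(\BA))$. Let $\theta_n$ be $\theta(L^nf)$ minus its mean. The integral in the lemma is $X^{1-N}\int_{[G]}\theta_n\Psi$, so we must prove that $\|\theta_n\|_2\ll q^n\|f\|_2$.

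At a finite split place $v$, the Mellin transform embeds $C_c^\infty(R(F_v)\bs G(F_v))$ in the family of normalized induced representations $\chi_1\times1_{\GL_{N-2}}\times\chi_2$. We use the Bernstein center. It shows that a representation $\Pi$ contributes to the spectral decomposition of $\theta_n$ only if $\Pi_v$ has the cuspidal support of a member of this family.

Take such a $v$ at which $f$ is unramified. Then $\Pi_v$ has the Satake exponent $(N-3)/2$. By (A3), some block of the parameter of $\Pi$ has $b_i\geq N-2$, and its $\tau_i$ is a character. The value $b_i=N-1$ is excluded by the parity of the exponents. If $b_i=N$, then $\Pi$ is a character. It does not contribute, since a non-trivial character is non-trivial on $R(\BA)$. Hence $b_i=N-2$. By (A3) at $u$, the characters $\chi_1,\chi_2$ of $F_u^\times$ have the same exponents as the cuspidal support of a unitary representation of $\GL_2(F_u)$. Therefore $y=(\chi_1/\chi_2)(\varpi)$ satisfies $q^{-1}\leq|y|\leq q$.

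The operator $L+L^{-1}$ acts on the family at $u$ by
$$y+y^{-1}=\big(\chi_1(\varpi)+\chi_2(\varpi)\big)\big(\chi_1(\varpi)^{-1}+\chi_2(\varpi)^{-1}\big)-2 .$$
This is a regular function of the cuspidal support, so it is given by an element of the Bernstein center. On the $\Pi$-components we thus have $\theta_{n+1}+\theta_{n-1}=(y+y^{-1})\theta_n$. Solving this recurrence gives $\|\theta_n\|_2\ll q^n(\|\theta_0\|_2+\|\theta_1\|_2)$, and \eqref{apriori} completes the proof.
\end{proof}

\subsection{The amplification}
Put $m=\lfloor N/2\rfloor-1$. In $G(V^{(1)})(F_u)=\GL_{N-2}(F_u)$, let $n(B)$ be the unipotent matrix with $B\in\Mat_m(F_u)$ in the upper right corner. For $T=q^j$ with $j\geq0$, put
$$
\CK=(\GL_m(\CO)\times\GL_m(\CO))\ltimes n(\Mat_m(\CO)),\qquad h=\diag(\varpi^jI_m,I_{N-2-m}).
$$
The two factors $\GL_m$ act on the first and the last $m$ coordinates. For $\varphi_1,\varphi_2\in\pi$ define
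$$
\Psi_{x,T}(\varphi_1,\varphi_2)=\int_\CK z(x)kh\varphi_1\cdot\ol{kh\varphi_2}\,dk,
$$
where $\CK$ has volume one. Both $\CK$ and $h$ lie in $R(F_u)$. They commute with $z(x)$ and preserve $\mu_t$. Hence
\begin{equation}\label{amplified}
C(x)-c(x)=\mu_t(\Psi_{x,T}(\varphi,\varphi)).
\end{equation}
Note that all the vectors $kh\varphi_i$ are fixed by the principal congruence subgroup $K(j+j_0)$ of $K_u=\GL_N(\CO)$, where $j_0$ does not depend on $j$.

\begin{lem}\label{smooth}
There is a finite set $\Phi\subset\pi$ of archimedean derivatives of $\varphi$ such that, for all $x$ and $T$,
$$C(x)-c(x)\ll X^{2-N}(\|x\|T)^N\max_{\varphi_1,\varphi_2\in\Phi}\|\Psi_{x,T}(\varphi_1,\varphi_2)\|_2 .$$
\end{lem}

\begin{proof}
Put $\Psi=\Psi_{x,T}(\varphi,\varphi)$. We construct measures $\nu=\otimes\nu_v$ for Lemma \ref{equi}, all supported in one compact set.

For $v\notin S$, let $\nu_v$ be the Haar probability measure of $K_v\cap z(x)K_vz(x)^{-1}$. This group fixes $\Psi$. Give the image of $K_v$ in $R(F_v)\bs G(F_v)$ the volume one. Then the density of $\nu_v$ is at most $\|x\|_v^{2N}$, by \eqref{spherical}.

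For $v\in S$, grade $\mathfrak g=\bigoplus_{|i|\leq2}\mathfrak g_i$ so that $\mathfrak u=\mathfrak g_1\oplus\mathfrak g_2$. The sum of $\mathfrak g_{-2}$, $\mathfrak g_{-1}$ and the Lie algebra of $\{a(t)\}$ is a complement to that of $R$. Choose a graded basis $Y_1,\dots,Y_{2N-1}$ of it with $Y_1\in\mathfrak g_{-2}$. Then $\Ad(z(-x))Y_i$ is a polynomial in $x$, of degree two for $i=1$ and at most one otherwise. Let $\delta=x_v$ if $|x_v|_v>1$, and $\delta=1$ otherwise. Put
$$Y_1'=\delta^{-2}Y_1,\qquad Y_i'=\delta^{-1}Y_i\quad(i>1),\qquad s(y)=\prod_i\exp(y_iY_i').$$
The elements $Y_i'$ and $\Ad(z(-x_v))Y_i'$ are bounded independently of $x$. For $y$ in a small fixed box, the map $y\mapsto R(F_v)s(y)$ is injective, with Jacobian $\asymp\|x\|_v^{-2N}$.

If $v\in S$ is finite, take a box of small fixed radius $\varepsilon$, or of radius $\varepsilon/T$ if $v=u$. On this box $s(y)$ fixes $\Psi$. Let $\nu_v$ be the image of its uniform probability measure. The density is locally constant and $\ll\|x\|_v^{2N}$, with an extra factor $T^{2N}$ if $v=u$.

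At the archimedean places, take real coordinates $y_i\in[0,\varepsilon]$. In each of them, apply the identity
$$A(0)=\varepsilon^{-1}\int_0^\varepsilon\big(A(y)-(\varepsilon-y)A'(y)\big)\,dy$$
to $A(y)=\mu_t(s(y)\Psi)$. Each derivative of $s(y)\Psi$ that occurs is a sum of terms $s(y)D\Psi$. Here $D$ is a product of boundedly many elements of $\mathfrak g$, which are bounded together with their images under $\Ad(z(-x))$. By the Leibniz rule, $D\Psi$ is a combination, with bounded coefficients, of the functions $\Psi_{x,T}(\varphi_1,\varphi_2)$ with $\varphi_1,\varphi_2$ in a fixed finite set $\Phi$.

Altogether, $\mu_t(\Psi)$ is a sum of boundedly many terms $\int\mu_t(g\Psi_{x,T}(\varphi_1,\varphi_2))\,d\nu(g)$. In each term the density satisfies $\|f\|_1\ll1$ and $\|f\|_\infty\ll(\|x\|T)^{2N}$. The lemma follows from \eqref{amplified} and Lemma \ref{equi}.
\end{proof}

The next proposition is the source of the saving on the minor arcs.

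\begin{prop}\label{key}
For $\varphi_1,\varphi_2\in\Phi$ we have
$$\|\Psi_{x,T}(\varphi_1,\varphi_2)\|_2^2\ll\|x^S\|^{-23}+T^{100N+1-m^2}.$$
\end{prop}

\begin{proof}
Put $\Theta_i=\Theta_i(k,k')=kh\varphi_i\cdot\ol{k'h\varphi_i}$. These functions are uniformly bounded and fixed by $K^SK(j+j_0)$. Expanding the square and regrouping the four factors, we find
\begin{equation}\label{regroup}
\|\Psi_{x,T}(\varphi_1,\varphi_2)\|_2^2=\iint_{\CK\times\CK}\pair{z(x)\Theta_1,\Theta_2}\,dk\,dk' .
\end{equation}
Call a constituent of $L^2([G])$ {\sl small} if its parameter has a block with $b_i>N-25$. Let $\Theta_i^{\rm sm}$ be the projection of $\Theta_i$ to the small spectrum. By (A1), the Satake exponents outside $S$ of the remaining constituents of $\Theta_i$ are at most $(N-25)/2$. So \eqref{spherical} gives
$$|\pair{z(x)\Theta_1,\Theta_2}|\leq\|x^S\|^{-23}\|\Theta_1\|_2\|\Theta_2\|_2+\|\Theta_1^{\rm sm}\|_2\|\Theta_2^{\rm sm}\|_2 .$$
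Write $\Theta=\Theta_i$ and $\varphi'=h\varphi_i$. It remains to prove that
\begin{equation}\label{smallmass}
\iint\|\Theta^{\rm sm}\|_2^2\,dk\,dk'\ll T^{100N+1-m^2}.
\end{equation}

Let $\Pi$ be small. By (A3), $\Pi_u$ is induced from a character of $\GL_b(F_u)$ and a representation of $\GL_{N-b}(F_u)$, for some $b>N-25$. By Frobenius reciprocity, each $K_u$-type of $\Pi_u$ has a non-zero $\SL_{N-25}(\CO)$-fixed vector. Hence all $K_u$-types of $\Theta^{\rm sm}$ occur in the permutation representation on
$$K_u/\SL_{N-25}(\CO)K(j+j_0).$$
Its dimension $D$ satisfies $D\ll T^{N^2-(N-25)^2+1}\leq T^{50N}$. Let $p$ be the idempotent on $\CK$ attached to the set of $\CK$-types $\kappa$ occurring in this representation. Then $|p|\leq\sum(\dim\kappa)^2\leq D^2$, and $\|\Theta^{\rm sm}\|_2^2\leq\pair{p\Theta,\Theta}$.

For $y\in[G]$, define $A_y\in L^2(\CK)$ by $A_y(k)=\varphi'(yk)$. For $g\in\CK$ we have
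$$
\iint\pair{g\Theta,\Theta}\,dk\,dk'=\int_{[G]}\Big|\int_\CK A_y(gk)\ol{A_y(k)}\,dk\Big|^2dy .
$$
Let $A_{y,\kappa}$ and $\varphi'_\kappa$ be the isotypic components under right translation by $\CK$, where $\kappa$ now runs over all $\CK$-types. We apply Schur orthogonality in $g$, and then the bound $\|A_{y,\kappa}\|_2\leq\|\varphi_i\|_\infty$. This gives
\begin{equation}\label{schur}
\iint\|\Theta^{\rm sm}\|_2^2\,dk\,dk'
\leq D^2\int_{[G]}\sum_\kappa\frac{\|A_{y,\kappa}\|_2^4}{\dim\kappa}\,dy
\ll D^2\sum_\kappa\frac{\|\varphi'_\kappa\|_2^2}{\dim\kappa}.
\end{equation}

The set of $B\in\Mat_m(F_u)$ with given $x_1,\dots,x_m$ has volume $\ll\prod_l x_l^{2m-2l+1}$. Since $2m\leq N-2$, the bound \eqref{decay} shows that $\pair{n(B)\varphi_i,\varphi_i}$ is integrable in $B$. Moreover $h^{-1}n(B)h=n(\varpi^{-j}B)$. So for each character $\omega$ of $\Mat_m(\CO)$, the $\omega$-component of $\varphi'$ satisfies
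$$\|\varphi'_\omega\|_2^2\leq T^{-m^2}\int_{\Mat_m(F_u)}|\pair{n(B)\varphi_i,\varphi_i}|\,dB\ll T^{-m^2}.$$
The characters that occur are trivial on $\varpi^{j+j_0}\Mat_m(\CO)$. They fall into at most $(j+j_0+1)^m\ll T$ orbits $\Omega$ under $\CK$. Each $\kappa$ lies over a single orbit $\Omega$, and $\dim\kappa\geq|\Omega|$. Hence
$$\sum_\kappa\frac{\|\varphi'_\kappa\|_2^2}{\dim\kappa}\leq\sum_\Omega\frac1{|\Omega|}\sum_{\omega\in\Omega}\|\varphi'_\omega\|_2^2\ll T^{1-m^2}.$$
Together with \eqref{schur}, this proves \eqref{smallmass} and the proposition.
\end{proof}

\subsection{The circle method}
Put $\eta=5/N$ and $\mathfrak M=\{x\in\BA:\|x\|\leq X^{1-\eta}\}$. We need the following form of Dirichlet's approximation theorem.

\begin{lem}\label{dirichlet}
If the coset $x+\lambda F$ does not meet $\mathfrak M$, then it contains an element $x'$ with $\|x'\|\ll X^{1+\eta}$ and $\|x'^S\|\gg X^{1-\eta}$.
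\end{lem}

\begin{proof}
Put $g=\left(\begin{smallmatrix}0&\lambda\\1&x\end{smallmatrix}\right)$. Define the height of a non-zero vector in $F^2g$ to be the product of its local maximum norms. The height of $(b,d)g=(d,\lambda b+dx)$ is $\|x+\lambda b/d\|$ if $d\neq0$, and it is $X^2$ if $d=0$. So all heights are at least $X^{1-\eta}$.

By reduction theory, $g\in\GL_2(F)\diag(y_1,y_2)\omega$, with $\omega$ in a fixed compact subset of $\GL_2(\BA)$. Here $y_1\gg y_2$ are positive real numbers, viewed as ideles supported at infinity, and $|y_1y_2|\asymp X^2$. The vector $(0,y_2)\omega$ has height $\asymp|y_2|$. Hence $|y_1|\ll X^{1+\eta}$.

Choose a positive integer $b\asymp y_1/y_2$ which is a unit at the finite places of $S$. The vectors $(y_1,iby_2)\omega$ with $i=0,1,\dots,|S|$ lie in $F^2g$ and have height $\ll|y_1|$. At each $v\in S$, both of their coordinates are $\ll|y_1|_v$. The first coordinate is $\gg|y_1|_v$ for all but at most one $i$, since otherwise the first column of $\omega_v$ would be small. Choose an $i$ which is not exceptional at any $v\in S$, and let $x'$ be the second coordinate divided by the first. Then $x'\in x+\lambda F$, it is bounded at $S$, and $X^{1-\eta}<\|x'\|\ll X^{1+\eta}$.
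\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
If $x\neq x'$ are congruent modulo $\lambda F$, then $X^2=|x-x'|\ll\|x\|\|x'\|$. So for large $X$ the set $\mathfrak M$ injects into $\BA/\lambda F$, which has volume $X^2$.

For $x\in\mathfrak M$, we use Lemma \ref{smooth} with $T=1$ and the boundedness of cusp forms. This gives
$$C(x)-c(x)\ll X^{2-N}X^{N-5}=X^{-3}.$$

Represent every other coset by an element $x$ as in Lemma \ref{dirichlet}, and take $T\asymp X^{1/N}$. Since $N\geq500$, we have $23(1-\eta)\geq22$ and $m^2\geq(N-3)^2/4\geq122N+1$. So Proposition \ref{key} gives $\|\Psi_{x,T}(\varphi_1,\varphi_2)\|_2\ll X^{-11}$. By Lemma \ref{smooth} and \eqref{cbound},
$$C(x)\ll|c(x)|+X^{2-N}\cdot X^{N+5}\cdot X\cdot X^{-11}\ll X^{-3}.$$

Hence the right side of \eqref{circle} is $\int_{\mathfrak M}c(x)\psi(-\beta x/\lambda)\,dx+O(X^{-1})$. Finally, $\|x\|^{-4}$ is integrable over $\BA$. So by \eqref{cbound}, the integral of $|c|$ over the complement of $\mathfrak M$ is $O(X^{-1})$. This completes the proof of the theorem.
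\end{proof}

\section{The non-vanishing of the first Bessel module}\label{sec5}

In this section we prove Part (a) of Theorem \ref{main}.

Suppose that some $\pi_v$ is holomorphic. For $\ell\geq1$ and anisotropic $w$, the restriction of $\psi_{\ell,w}$ to $U(F_v)$ is non-trivial. By Proposition \ref{local}, all Bessel coefficients of positive depth vanish.

Suppose now that no $\pi_v$ is holomorphic. Fix a finite place $v_0$ split in $E$. Choose $\varphi=\otimes\varphi_v$ with $Q_v(\varphi_v)>0$ for every $v$, and with $\varphi_{v_0}$ as in Lemma \ref{split}. This is possible by Proposition \ref{local}, because \eqref{spherical} gives $Q_v=1+O(q_v^{-2})$ on the spherical unit vector for almost all $v$. Then
$$\int_\BA\pair{z(x)\varphi,\varphi}\,dx=\prod_vQ_v(\varphi_v)>0 .$$
By Theorem \ref{asymptotic} with $\beta=0$, the function $\varphi_0$ is non-zero at some point of $P(\BA)$. Its Fourier expansion along $U/Z$ is
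$$\varphi_0=\sum_{w\in V^{(1)}}\varphi^{1,w}.$$
So there are $w\in V^{(1)}$ and $g\in M(\BA)$ with $\varphi^{1,w}(g)\neq0$.

The conditions on Jacquet modules in Lemma \ref{split} are preserved by $M(F_{v_0})$. Hence $w$ is anisotropic, and the function $h\mapsto\varphi^{1,w}(hg)$ on $[H_w]$ is a cuspidal vector for $H_w(F_{v_0})$. All its constant terms therefore vanish. It is bounded and non-zero, so it has a non-zero projection to an irreducible cuspidal representation $\sigma$ of $H_w(\BA)$. The component $\sigma_{v_0}$ is supercuspidal. By (A3), the parameter of $\sigma$ is simple and generic. The central value is non-zero by Theorem \ref{descent}. This proves Part (a).

\section{On the generic summand conjecture}\label{sec6}

At depth zero, and at depth one for orthogonal groups, weak approximation can replace the circle method.

\begin{prop}\label{soft}
The representation $\pi$ has a non-zero Bessel period with a cuspidal representation $\sigma$ of $H_w(\BA)$, whose parameter is generic, in each of the following cases.
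\begin{enumerate}
\item The depth is zero, and $w\in V$ is any given anisotropic vector.
\item The depth is one, $G$ is orthogonal and isotropic, and $w$ is suitably chosen.
\end{enumerate}
\end{prop}

\begin{proof}
Choose two large primes $p$ and $p'$ such that $G$ splits at all places above them. In case (1) we require the same of $H_w$. Let $\Sigma$ consist of all places above $p$ and one place $v_0$ above $p'$.

In case (1), Lemma \ref{unramified} gives non-zero vectors $\varphi_v\in\pi_v$ for $v\in\Sigma$, which are good for $v\mid p$ and cuspidal for $v=v_0$. In case (2), choose for each $v\in\Sigma$ a vector $w_v\in V^{(1)}_v$ of unit norm with $H_{w_v}$ split. Take non-zero vectors of the same kinds in $J_{1,w_v}(\pi_v)$, and let the $\varphi_v$ be their lifts from Lemma \ref{localize}.

Complete these to a non-zero pure tensor $\varphi\in\pi$. The variety $G$ is rational, so it satisfies weak approximation, and $G(F)G(\BA^\Sigma)$ is dense in $G(\BA)$. After translating the components outside $\Sigma$, we may therefore assume that $\varphi(1)\neq0$.

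In case (2) the group $U$ is abelian, so $\varphi(1)=\sum_w\varphi^{1,w}(1)$. Choose a $w$ whose term is non-zero. By Lemma \ref{localize}, $w\in M(F_v)w_v$ for $v\in\Sigma$. So $w$ is anisotropic and $H_w$ splits at $\Sigma$.

In both cases we have a non-zero bounded function $\varphi^{\ell,w}$ on $[H_w]$. It is a good vector at each $v\mid p$ and a cuspidal vector at $v_0$. As in \S\ref{sec5}, it has a non-zero projection to an irreducible cuspidal $\sigma$. For $v\mid p$, the component $\sigma_v$ is unramified, and no two of its Satake eigenvalues have ratio $q_v$. By (A1), a block with $b_i\geq2$ would produce two such eigenvalues. So the parameter of $\sigma$ is generic.
\end{proof}

We can now complete the proof of Theorem \ref{main}. Part (c) follows from case (1) of Proposition \ref{soft} and Theorem \ref{descent}. Case (1) also proves Conjecture \ref{gsc} when $\ell_0(\pi)=0$. When $\ell_0(\pi)=1$, the conjecture follows from case (2) if $G$ is orthogonal, and from Part (a) if $G$ is unitary and $N\geq500$. Since $\ell_0(\pi)$ is at most the Witt index of $V$, Part (b) follows.

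\begin{rmk}
The condition $\beta=0$ is detected by translation along $Z$, and this is what allows the regrouping \eqref{regroup}. At the next depth one has to detect the quadratic condition $\pair{w,w}=0$. Our argument gives no saving there.
\end{rmk}

\end{document}
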